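\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb, enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}{Claim}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}

\title{Clique Decompositions of Random Hypergraphs via Shattering}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A \emph{$K_q^r$-decomposition} of an $r$-graph is a partition of its
edges into cliques on $q$ vertices. For all $q>r\geq 2$ there is a
constant $C$ such that a random $r$-graph, conditioned on the necessary
divisibility conditions, is likely to have a $K_q^r$-decomposition once
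an edge expects to lie in $\log^C n$ cliques. This remains true when the
cliques must come from a random palette. In particular, the threshold
for $K_q$-decompositions of random graphs is $n^{-2/(q+1)}$, up to a
polylogarithmic factor, for every $q$. The absorbers in the proof come
from the nibble, the pigeonhole principle, and the Sauer--Shelah lemma.
\end{abstract}
\maketitle

\section{Introduction}\label{Introduction}

The palette sparsification theorem of Assadi, Chen, and Khanna
\cite{ACK} says that a graph of maximum degree $\Delta$ stays
$(\Delta+1)$-colorable when each vertex keeps only $O(\log n)$ random
colors. Ashvinkumar and Kenney \cite{AK} derived it from the theorem of
Frankston, Kahn, Narayanan, and Park \cite{FKNP} on spread
distributions. They drew on a line of work on Latin squares and triple
systems which, after \cite{SSS} and \cite{KKKMO}, arrived at the
following.

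\begin{thm}\label{sts} (\cite{JP} and \cite{Kee2})
There is a constant $C$ with the following property. If
$n \equiv 1,3 \pmod 6$ and each triple of $[n]$ is kept independently
with probability $C\log n/n$, then with high probability (w.h.p.) the
kept triples include a Steiner triple system.
\end{thm}

In both results, once each constraint has logarithmically many random
ways of being met, all the constraints can be met together. We prove
this, with a larger power of the logarithm, for decompositions of
sparse random hypergraphs into cliques.

Fix $q>r\geq 2$ and put $k=\binom qr$ and $D=\binom{n-r}{q-r}$. A
\emph{graph} is a set of $r$-subsets (\emph{edges}) of $[n]$, and
$\Delta(G)$ is the largest number of edges of $G$ containing an
$(r-1)$-set. A \emph{clique} is a $q$-subset $Q$ of $[n]$, and
$\partial Q$ is the set of its $k$ edges. Given a palette $W$ of
cliques, a \emph{$W$-packing} of $G$ is a set of cliques $Q \in W$ whose
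edge sets are disjoint and contained in $G$. If some $W$-packing covers
$G$, then $G$ is \emph{$W$-decomposable}. For this $G$ must be
\emph{divisible}: for $0\leq i<r$, the number of edges containing any
$i$-set must be a multiple of $\binom{q-i}{r-i}$.

Write $H(p,\pi)$ for the random pair $(G,W)$ in which each edge lies in
$G$ with probability $p$ and each clique lies in $W$ with probability
$\pi$, all independently. The expected number of ways to cover a given
edge of $G$ is
$$d=\pi p^{k-1}D.$$

The classical case is $r=2$, $\pi=1$, where one asks when $G(n,p)$ can
be decomposed into copies of $K_q$, apart from the few edges that
divisibility forces one to discard. The predicted answer is
$p\approx n^{-2/(q+1)}$, the point at which $d$ becomes large. See
Yuster \cite{Yus} for triangles, and Delcourt, Kelly, and Postle
\cite{DKP1} in general. The latter authors proved:

\begin{thm}\label{dkp1} (\cite{DKP1})
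Let $p\geq n^{-1/(q+0.5)}$, or let $q=3$ and $p\geq n^{-1/3+\beta}$ for
a fixed $\beta>0$. Then w.h.p.\ $G(n,p)$ has a $K_q$-packing that misses
at most $(q-2)n+O(1)$ edges.
\end{thm}

For general $r$, Keevash's theorem on the existence of designs
\cite{Kee1} handles $p\geq n^{-c}$ for a very small $c>0$. The threshold
for \emph{fractional} decompositions was recently found for all $q$ and
$r$; see Tran \cite{Tra}. At the other extreme, $p=1$, Kang, Kelly,
K\"uhn, Methuku, and Osthus \cite{KKKMO} conjectured that
$d=\omega(\log n)$ suffices. For $r=2$, Delcourt, Kelly, and Postle
\cite{DKP2} reached $\pi=n^{-(q-6)/2}$, and asked what happens when $p$
and $\pi$ are both small.

Our main theorem treats all $q$, $r$, $p$, and $\pi$.

\begin{thm}\label{main}
For all $q>r\geq 2$ there is a $C$ such that, if $d\geq\log^C n$, then
w.h.p.\ $(G,W)=H(p,\pi)$ has the following property. Every divisible
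graph $\tilde G\supseteq G$ with
$$\Delta(\tilde G\setminus G)\leq pn/\log^{12}n$$
is $W$-decomposable.
\end{thm}

\begin{cor}\label{binomial}
Let $d\geq\log^{C+1}n$, $p\leq 1/2$, and $(G,W)=H(p,\pi)$.
\begin{enumerate}[(a)]
\item Conditioned on being divisible, $G$ is w.h.p.\ $W$-decomposable.
\item W.h.p.\ $G$ has a $W$-packing that misses $O(n^{r-1})$ edges.
\item If $r=2$, then w.h.p.\ the largest $W$-packing of $G$ has exactly
$$\Big\lfloor\frac1q\sum_v\Big\lfloor\frac{\deg_G(v)}{q-1}\Big\rfloor\Big\rfloor$$
cliques.
\end{enumerate}
\end{cor}

\begin{cor}\label{regular}
Let $r=2$ and $n^{1-2/(q+1)}\log^{C}n\leq\Delta\leq n/\log^{40}n$, with
$q-1\mid\Delta$ and $q(q-1)\mid\Delta n$. Then w.h.p.\ the random
$\Delta$-regular graph has a $K_q$-decomposition.
\end{cor}

Larger degrees are covered by \cite{DKP1}. The exponents of $n$ in these
results are optimal, since an edge lies in no usable clique with
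probability at least about $e^{-d}$. We do not obtain the optimal power
of $\log n$, which should be $1$.

The absorbers of \cite{DKP1} and \cite{DKP2} are assembled from
switchings of bounded size. For $q\geq 4$ a random graph near the
threshold has no such switchings (\S\ref{Obstruction}). Our absorbers
are instead large graphs, found by counting. The nibble nearly
decomposes each of exponentially many graphs, and there are few possible
leftovers. So many of these graphs share a single leftover, and they
form a family large enough to shatter a nearly random set of
coordinates. This gives an absorber (Proposition \ref{shatter}).

Several other ingredients are borrowed. We use the omni-absorber of
Delcourt and Postle \cite{DP} as a template, as was done in \cite{DKP1}
and \cite{DKP2}. Anti-edges and anti-cliques are used as in \cite{DKP3}.
The regularity boost in Section \ref{Bulk} is that of Glock, K\"uhn, Lo,
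and Osthus \cite{GKLO}. The idea of combining a probability bound
$e^{-o(m)}$ with concentration goes back at least to Frieze \cite{Fri},
and comparison with a planted model at this scale appears in \cite{AC}.

Section \ref{Basics} fixes notation and deduces the corollaries, and
Section \ref{Tools} collects tools. Section \ref{Warmups} contains a
covering lemma and the shattering argument. Section \ref{Outline}
reduces Theorem \ref{main} to two statements. The first is proved in
Sections \ref{Pools} and \ref{Absorber}, and the second in Section
\ref{Bulk}.

\section{Basics and Notation}\label{Basics}

Asymptotics are as $n\to\infty$ with $q,r$ fixed, and we treat large
numbers as integers where rounding is harmless. We identify a graph with
its indicator vector. The divisibility conditions make sense for all
integer vectors, and define a subgroup containing every $\partial Q$.

A \emph{host} is a pair $H=(G,W)$, which we also regard as the set
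$G\cup W$. A \emph{clique of $H$} is a $Q\in W$ with
$\partial Q\subseteq G$. For $e\in\partial Q$, the graph
$\partial Q\setminus\{e\}$ is an \emph{anti-edge}, and together with $Q$
it forms a \emph{block} with \emph{base} $e$. An \emph{extension} of $e$
in $H$ is a block with base $e$ that is contained in $H$. The base need
not lie in $G$.

The conclusion of Theorem \ref{main} is increasing in $W$. So in proving
it we lower $\pi$ until $d=\log^C n$, where $C\geq 40k$ will be fixed in
Section \ref{Bulk}. Put
$$\eps=1/\log n.$$
A \emph{$t$-host} is a copy of $H(tp,t\pi)$, where always
$\eps^{12}\leq t\leq 1$. In a $t$-host an $r$-set expects
$d_t:=t^kd\geq\log^{28k}n$ extensions. For a set $T$ of edges and
cliques, $w_t(T)$ is the probability that a $t$-host contains $T$. Thus
$w_t(T)=t^{|T|}w_1(T)$.

If $\pi'p'^{\,k-1}D\geq 1$, then $p'\geq n^{-(q-r)/(k-1)}$. Since
$k-1\geq r(q-r)$ and $u\mapsto\binom ur$ is strictly convex, this gives
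\begin{align}\label{balanced}
p'\geq n^{-1/r}\qquad\text{and}\qquad
p'^{\binom ur-1}n^{u-r}\geq n^{\Omega(1)}\quad(r<u<q).
\end{align}
Hence, if all members of $T$ lie inside a set $U$ of $u$ vertices, with
$r\leq u\leq q$, then
\begin{align}\label{weight}
w_t(T)\geq
\begin{cases}
tp\,n^{r-u}&\text{always,}\\
n^{r-u}&\text{if some $r$-subset of $U$ is not in $T$.}
\end{cases}
\end{align}

We now deduce the corollaries.

\begin{proof} \emph{(Theorem \ref{main} $\implies$ Corollary \ref{binomial})}
Let $\A$ be the group of integer vectors modulo divisible ones, and let
$[G]$ be the class of $G$. Then $|\A|=e^{O(n^{r-1})}$, and the exponent
of $\A$ divides $q!$. For a character $\chi$ of $\A$, let $s(\chi)$ be
the number of edges $e$ with $\chi(e)\neq1$.

Since $\chi(\partial Q)=1$ for all $Q$, the character $\chi$ is
determined by its values on the edges meeting any one $(q-r)$-set. Some
such set meets at most $q^2s(\chi)/n$ edges with $\chi(e)\neq1$. So
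$\chi\neq1$ implies $s(\chi)\geq n/q^2$, and at most $n^{O(s/n)}$
characters have $s(\chi)=s$. Put $\sigma=\eps^{13}p$. By
(\ref{balanced}), for every fixed $c>0$,
\begin{align}\label{charsum}
\sum_{\chi\neq1}e^{-c\sigma s(\chi)}=o(1).
\end{align}

Split $G$ at random into binomial graphs $G_1,G_2$ of densities
$p-\sigma$ and $\sigma$. Fix $i\in\{1,2\}$. Each edge avoids $G_i$ with
probability at least $1/2$, and then lies in $G$ with conditional
probability in $[\sigma,1/2]$. Therefore
$\E\big|\E[\chi(G)\mid G_i]\big|\leq e^{-\Omega(\sigma s(\chi))}$. By
Fourier inversion and (\ref{charsum}),
\begin{align}\label{equi}
\P(\mathcal B,\ [G]=x)=(\P(\mathcal B)+o(1))/|\A|,
\end{align}
uniformly over $x\in\A$ and events $\mathcal B$ determined by $(G_i,W)$.

W.h.p.\ $(G_1,W)$ satisfies the conclusion of Theorem \ref{main}, and
w.h.p.\ $\Delta(G_2)\leq2\sigma n$. By (\ref{equi}), both events remain
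likely given $[G]=0$. This proves (a). For (b) and (c) it is enough to
find $L\subseteq G_2$ of the right size with $[L]=[G]$, since then
$G\setminus L$ is $W$-decomposable.

For (b), consider a uniformly random subgraph of $G_2$. Given $G_2$, the
nontrivial Fourier coefficients of its class have absolute sum less than
$1$ w.h.p., by (\ref{charsum}) and Markov's inequality. In that case
every class is attained by a subgraph of $G_2$. Take a minimal
$L\subseteq G_2$ with $[L]=[G]$. It has no nonempty divisible subgraph,
so $|L|\leq q!(1+\log|\A|)=O(n^{r-1})$ by the standard bound on the
Davenport constant \cite[Theorem 1.1]{AGP}.

For (c), call the displayed number $a$. It is an upper bound, as $v$
lies in at most $\lfloor\deg_G(v)/(q-1)\rfloor$ cliques of a packing.
Let $f(v)$ be the least nonnegative residue of $\deg_G(v)$ modulo $q-1$.
Increase $f$ by $q-1$ at the first few vertices (fewer than $q$ of
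them), so that $\sum f(v)=2|G|-q(q-1)a$. The function $f$ depends only
on $[G]$, and any $L\subseteq G_2$ with degree sequence $f$ will do.

Taking degrees modulo $q-1$ maps $\A$ onto a subgroup of index at most
$2$ in $\mathbb Z_{q-1}^n$. So for almost every class, $\Omega(n)$
vertices have $f(v)=1$. Fix such a class. Form $2q$ sets by putting each
$v$ with $f(v)\geq2$ in the first $f(v)$ of them. Then distribute the
vertices with $f(v)=1$ so that every set has even size $\Omega(n)$.
Split $G_2$ at random into $2q$ parts. W.h.p.\ the $j$th part has a
perfect matching on the $j$th set for each $j$, and these matchings form
the required $L$. Now apply (\ref{equi}) with $i=2$ and sum over
classes.
\end{proof}

\begin{proof} \emph{(Theorem \ref{main} $\implies$ Corollary \ref{regular})}
By \cite{DFRS}, if $\delta<1$ is a large enough multiple of
$(\Delta/n+\log n/\Delta)^{1/3}$, or larger, then the uniform random
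graph with $(1-\delta)\Delta n/2$ edges can be coupled to lie w.h.p.\ in
the random $\Delta$-regular graph $\tilde G$. Take $\delta=\eps^{13}$
and $p=(1-2\delta)\Delta/n$. Then w.h.p.\ $\tilde G$ contains a copy $G$
of $G(n,p)$ with minimum degree at least $(1-3\delta)\Delta$. Apply
Theorem \ref{main} with $\pi=1$.
\end{proof}

\section{Tools}\label{Tools}

We need two results on decompositions with no restriction on the
cliques.

\begin{thm}\label{gklo} (\cite{GKLO}; see also \cite{DKP3})
For every divisible $r$-graph $L$ there is an $r$-graph $A$, on a larger
vertex set and with no edge inside $V(L)$, such that both $A$ and
$A\cup L$ decompose into cliques.
\end{thm}

\begin{thm}\label{omni} (\cite{DP})
There is a constant $c$ such that the following holds for every graph
$X$ with $\Delta(X)\leq n/c$. There are a graph $A$ disjoint from $X$
and a family $\F$ of cliques in $X\cup A$ such that
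\begin{itemize}
\item $\Delta(A)\leq c\max\{\Delta(X),n^{1-1/r}\log n\}$,
\item each edge lies in at most $c$ members of $\F$, and
\item $A\cup L$ is $\F$-decomposable for every divisible $L\subseteq X$.
\end{itemize}
\end{thm}

The next three results concern matchings in $k$-uniform hypergraphs. The
\emph{codegree} of two vertices is the number of edges containing both.

\begin{thm}\label{nibble} (\cite{PS} and \cite{Kah})
A $k$-uniform hypergraph with maximum degree at most $M$ and codegrees
$o(M)$ is a union of $(1+o(1))M$ matchings.
\end{thm}

\begin{thm}\label{reserves} (\cite{DP2}; as stated in \cite{DP})
For $\beta\in(0,1)$ there is an $\alpha>0$ such that the following holds
for large $M$. Consider a $k$-uniform multihypergraph on $V\sqcup V'$
with codegrees at most $M^{1-\beta}$. Suppose that each edge either lies
in $V$ or is a \emph{reserve edge}, with exactly one vertex in $V$, and
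that
\begin{itemize}
\item each vertex of $V$ is in between $(1-M^{-\beta})M$ and $M$ edges
inside $V$, and in at least $M^{1-\alpha}$ reserve edges;
\item each vertex of $V'$ is in at most $M$ edges.
\end{itemize}
Then some matching covers $V$.
\end{thm}

\begin{thm}\label{haxell} (\cite{Hax})
Suppose each edge of a $k$-uniform hypergraph on $V\sqcup V'$ has
exactly one vertex in $V$. Suppose that for every nonempty
$Z\subseteq V$ and every $Z'\subseteq V'$ with $|Z'|\leq2k|Z|$, some
edge meets $Z$ and avoids $Z'$. Then some matching covers $V$.
\end{thm}

A set system $\Xi$ \emph{shatters} $B$ if every subset of $B$ equals
$T\cap B$ for some $T\in\Xi$. We use Pajor's form of the Sauer--Shelah
lemma.

\begin{thm}\label{pajor} (\cite{Paj})
A finite set system $\Xi$ shatters at least $|\Xi|$ sets.
\end{thm}

We use the inequalities of Chernoff, McDiarmid, and Janson in their
usual forms. We also use Mecke's formula \cite{LP}: for a Poisson
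process $\Pi$ of intensity $\nu$ on a finite set,
$$\E\sum_{x\in\Pi}\psi(x,\Pi-x)=\sum_x\nu(x)\,\E\psi(x,\Pi).$$

\begin{lem}\label{counts}
Let $1\leq d':=\pi'p'^{\,k-1}D\leq\log^{O(1)}n$, and give each clique a
weight in $[0,1]$. With probability $1-n^{-\omega(1)}$, the following
hold in $H=H(p',\pi')$. For each $r$-set, the total weight of its
extensions is within $\sqrt{d'}\log^{3k}n$ of its mean. Each $(r+1)$-set
lies in at most $\log^{3k}n$ cliques of $H$.
\end{lem}
\begin{proof}
Let $P$ be a multilinear polynomial of degree at most $k$, with
nonnegative coefficients, in $n^{O(1)}$ independent Bernoulli variables.
Suppose every partial derivative of $P$ of positive order has mean
$O(1)$. The Kim--Vu inequality \cite{KV} then gives
$|P-\E P|=O(\sqrt{1+\E P}\,\log^{2k}n)$ with probability
$1-n^{-\omega(1)}$.

Given a set $U$ of $u>r$ vertices, count the $Q\in W$ that contain $U$
and whose edges not inside $U$ all lie in $G$. This count is at most $1$
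if $u=q$. Otherwise its mean is at most
$n^{q-u}\pi'p'^{\,k-\binom ur}=o(1)$, by (\ref{balanced}). This bounds
the derivatives needed for both assertions, and the mean needed for the
second.
\end{proof}

Call a $t$-host \emph{typical} if every $r$-set has $d_t\pm d_t^{2/3}$
extensions, every $(r+1)$-set lies in at most $\log^{3k}n$ of its
cliques, and every $(r-1)$-set lies in $(1\pm\eps)tpn$ of its edges. By
Lemma \ref{counts} and Chernoff's bound, a $t$-host is typical with
probability $1-n^{-\omega(1)}$.

We need spread only for sets of bounded size. For these, Janson's
inequality replaces \cite{FKNP} and gives an exponential bound.

\begin{lem}\label{janson}
Let $(S_i)_{i\in I}$ be sets, all with the same bounded numbers of edges
and cliques. Suppose each nonempty $T$ is contained in at most a
$w_t(T)/\lambda$ fraction of them. Then a $t$-host contains some $S_i$
with probability $1-e^{-\Omega(\lambda)}$.
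\end{lem}
\begin{proof}
Let $w=w_t(S_i)$ and $\mu=|I|w$. Grouping pairs by their intersection,
$$\bar\Delta:=\sum_{S_i\cap S_j\neq\emptyset}w_t(S_i\cup S_j)
\leq\sum_i\sum_{\emptyset\neq T\subseteq S_i}
\frac{|I|w_t(T)}{\lambda}\cdot\frac{w^2}{w_t(T)}=O(\mu^2/\lambda).$$
The probability of containing no $S_i$ is at most
$e^{-\mu^2/\bar\Delta}$.
\end{proof}

The last tool lets us treat disjoint random sets almost as if they were
independent. It is a variant of an inequality of Carlen, Lieb, and Loss
\cite{CLL}.

\begin{lem}\label{decouple}
Let each element $x$ of a finite set independently join at most one of
$H_1,\dots,H_\ell$, joining each with probability $\theta_x\leq1/\ell$.
Then for positive functions $\psi_a$,
$$\E\prod_a\psi_a(H_a)\leq\prod_a\big(\E\,\psi_a(H_a)^2\big)^{1/2}.$$
\end{lem}
\begin{proof}
Integrating out one element at a time reduces the claim to a single
element $x$. Scale so that $\psi_a(\emptyset)=1$, and write
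$\psi_a(\{x\})=1+y_a/\theta_x$. The left side is
$1+\sum y_a=\det(I+y\mathbf 1^{\top})$. Row $a$ of this matrix has
squared length
$$1+2y_a+\ell y_a^2\leq1+2y_a+y_a^2/\theta_x=\E\,\psi_a(H_a)^2.$$
Apply Hadamard's inequality.
\end{proof}

\section{Warmups}\label{Warmups}

\begin{prop}\label{cover}
Let $t\geq\eps^{10}$. W.h.p.\ a $t$-host has the following property. For
every graph $Z$ with $\Delta(Z)\leq\eps^2tpn$, the edges of $Z$ have
extensions whose anti-edges are pairwise disjoint.
\end{prop}
\begin{proof}
Put $t'=\eps^2t$. Fix such a $Z$, with $j\geq1$ edges, and a graph $Z'$
with at most $2kj$ edges. Consider the $jD$ blocks with base in $Z$. Let
$T$ be a nonempty subset of one of them, spanning a set $U$ of $u$
vertices.

There are $O(n^{q-u})$ blocks that contain $T$ and have their base
inside $U$, and if there is one then $T$ omits an $r$-subset of $U$. For
$i<r$, there are $O(t'pn^{r-i})$ bases meeting $U$ in $i$ vertices, each
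with $O(n^{q-u-r+i})$ blocks containing $T$. So by (\ref{weight}), $T$
lies in
$$O(Dw_{t'}(T))=O(\eps^2Dw_t(T))$$
of the blocks.

In particular, only $o(jD)$ of the blocks meet $Z'$. By Lemma
\ref{janson}, the host contains one of the others with probability
$1-e^{-\Omega(j\log^2n)}$. For each $j$ there are $n^{O(j)}$ pairs
$(Z,Z')$, so w.h.p.\ this happens for all pairs. Theorem \ref{haxell}
finishes the proof.
\end{proof}

A \emph{star} $b$ consists of a clique $F$, its \emph{center}, and a
\emph{petal} for each $e\in\partial F$. The petal at $e$ is a clique
meeting $F$ in exactly $e$, and the petals are vertex-disjoint outside
$F$. Let $\partial b$ be the union of the edge sets of the petals. The
\emph{anti-clique} of $b$ is the divisible graph
$\nabla b=\partial b\setminus\partial F$. We write $\St$ for the set of
all stars on $[n]$. A \emph{star of $H$} is one whose $k+1$ cliques are
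cliques of $H$.

\begin{defn}
Given a palette $W$, a graph $Y$ \emph{absorbs} the stars
$(b_i)_{i\in B}$ if $Y$ and the graphs $\nabla b_i$ are pairwise
disjoint, and $Y\cup\bigcup_{i\in B'}\nabla b_i$ is $W$-decomposable for
every $B'\subseteq B$.
\end{defn}

This property passes to subfamilies. It does not require the stars to
belong to any host.

\begin{prop}\label{shatter}
Let $m\to\infty$ and $\eta\to0$. Let $b_1,\dots,b_{3m}$ be stars of
$H=(G,W)$ with the $\partial b_i$ pairwise disjoint. Suppose that for at
least half of the sets $T\subseteq[3m]$, the graph
$G_T=\bigcup_{i\in T}\nabla b_i$ has a $W$-packing missing at most
$\eta m$ edges. Then an $e^{-o(m)}$ fraction of the $m$-sets
$B\subseteq[3m]$ satisfy:
\begin{itemize}
\item[$(*)$] some graph obtained from $\bigcup_{i\notin B}\partial b_i$
by deleting at most $\eta m$ edges absorbs $(b_i)_{i\in B}$.
\end{itemize}
\end{prop}
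\begin{proof}
The missed edges lie in a fixed graph of size $O(m)$, so there are
$e^{o(m)}$ possible leftovers. Hence, for some $L$ with $|L|\leq\eta m$,
the family
$$\Xi=\{T: L\subseteq G_T\text{ and }G_T\setminus L\text{ is $W$-decomposable}\}$$
has size $2^{3m-o(m)}$. By Theorem \ref{pajor}, $\Xi$ shatters a
uniformly random subset of $[3m]$ with probability $e^{-o(m)}$. Such a
subset has fewer than $m$ elements with probability $e^{-\Omega(m)}$,
and subsets of shattered sets are shattered. So $\Xi$ shatters an
$e^{-o(m)}$ fraction of the $m$-sets.

Let $B$ be shattered. Some member of $\Xi$ avoids $B$, so
$L\subseteq\bigcup_{i\notin B}\partial b_i$. Put
$Y=\big(\bigcup_{i\notin B}\partial b_i\big)\setminus L$. Given
$B'\subseteq B$, choose $T\in\Xi$ with $T\cap B=B'$. Then
$Y\cup\bigcup_{i\in B'}\nabla b_i$ is the disjoint union of
\begin{itemize}
\item the graph $G_T\setminus L$,
\item the centers of the $b_i$ with $i\in T\setminus B$, and
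\item the petals of the $b_i$ with $i\notin T\cup B$.
\end{itemize}
Each of these is $W$-decomposable.
\end{proof}

\subsection{An Obstruction}\label{Obstruction}
The decompositions just obtained for two different sets $B'$ may have
little in common. Near the threshold, local changes are not available.
Let $r=2$, and suppose a graph has two different decompositions. After
their common cliques are removed, every nonisolated vertex has degree at
least $2(q-1)$. If $p=o(n^{-1/(q-1)})$, then w.h.p.\ $G(n,p)$ has no
such subgraph of bounded size. For $q\geq4$ this range includes
$p=n^{-2/(q+1)}\log^{O(1)}n$.

\section{Outline}\label{Outline}

We expose $H=(G,W)$ in pieces. First, each edge and clique independently
joins at most one of the following, which are therefore pairwise
disjoint:
\begin{itemize}
\item two $\eps^{10}$-hosts, with graphs $X_1$ and $X_2$;
\item an $\eps^7$-host, with graph $X_0$;
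\item $\eps^5$-hosts $H_1,\dots,H_\ell$, where $\ell=\eps^{-3}$.
\end{itemize}
Next come $\ell$ \emph{fresh} $\eps^5$-hosts, independent of these and
of each other. The union $H'=(G',W')$ of all these hosts is binomial,
with densities $O(\eps^2p)$ and $O(\eps^2\pi)$. So we may write
$H=H'\cup H''$, where $H''=(G'',W'')$ is an independent copy of
$H(p'',\pi'')$ with $p''\sim p$ and $\pi''\sim\pi$.

W.h.p.\ $H$ and all the pieces of $H'$ are typical, so that
$\Delta(G')=O(\eps^2pn)$. Put $X=X_1\cup X_2$.

\begin{thm}\label{absorber}
W.h.p.\ there is a graph $A^*\subseteq G'\setminus X$ such that
$A^*\cup L$ is $W'$-decomposable whenever $L\subseteq X$ and $A^*\cup L$
is divisible.
\end{thm}

\begin{lem}\label{bulk}
Let $A^*\subseteq G'\setminus X$ be chosen before $H''$ is exposed. Then
w.h.p.\ $G\setminus(A^*\cup X_2)$ has a $W$-packing that misses only
edges of $X_1$.
\end{lem}

\begin{proof} \emph{(Theorem \ref{absorber} \& Lemma \ref{bulk} $\implies$ Theorem \ref{main})}
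Take the packing from Lemma \ref{bulk}. Given $\tilde G$, cover
$\tilde G\setminus G$ using anti-edges in $X_2$, by Proposition
\ref{cover}. What remains of $\tilde G$ is $A^*\cup L$ for some
$L\subseteq X$. It is divisible, and hence $W$-decomposable.
\end{proof}

To prove Theorem \ref{absorber}, we first show that each $H_a$ contains
a graph, called a pool, that absorbs most of a uniformly random family
of stars. The centers of these stars need not be present in $G$. This
lets us imitate constructions that are too dense to occur in $G$: replace
each edge by an anti-edge, so that cliques become anti-cliques, and hand
the anti-cliques to the pools. We do this for a randomized version of
the absorber in Theorem \ref{omni}.

\section{Pools}\label{Pools}

Let $m=\eps^6p\binom nr$, and let $\gamma>0$ be a small constant, to be
fixed in \S\ref{Process}. A \emph{pool} in a host is a subgraph $Y$ of
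its graph that, with the palette of the host, absorbs $m$ independent
uniform members of $\St$ with probability at least $e^{-\gamma m}$. In
particular, a pool is decomposable.

\begin{lem}\label{pool}
W.h.p.\ an $\eps^5$-host contains a pool.
\end{lem}
\begin{proof}
In this proof $H=(G,W)$ denotes the $\eps^5$-host. Put
$d_*=d_{\eps^5}$, and let $w$ be the probability that a given star is a
star of $H$.

Fix a typical $H$, so that $m\sim\eps|G|$. A star of $H$ can be built
one clique at a time, each attached along an edge already chosen. Each
step has $(1+o(1))d_*$ options, and at most $\log^{3k}n$ of them contain
any given further vertex. It follows that:
\begin{enumerate}[(i)]
\item $H$ has $(1+o(1))|G|d_*^{k+1}/k=(1+o(1))|\St|w$ stars;
\item each edge of $G$ lies in $\nabla b$ for $(1+o(1))(k-1)d_*^{k+1}$
of them, and in $\partial b$ for $O(d_*^{k+1})$ of them;
\item any two edges lie in $\partial b$ for $O(d_*^k\log^{3k}n)$ of them.
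\end{enumerate}

Draw stars of $H$ uniformly and independently, discarding any that
shares an edge with a star already kept. Stop when $3m$ stars
$b_1,\dots,b_{3m}$ have been kept. By (i) and (ii), each draw is
discarded with conditional probability $O(\eps)$.

\begin{clm}\label{nearly}
For some $\eta=o(1)$ not depending on the typical host $H$, w.h.p.\
$b_1,\dots,b_{3m}$ satisfy the hypothesis of Proposition \ref{shatter}.
\end{clm}
\begin{proof}
\renewcommand{\qedsymbol}{$\square_1$}
Toss a fair coin for each draw. Let $T$ index the kept stars that get
heads. Let $G^\circ$ be the union of the anti-cliques of those among the
first $3m$ draws, kept or not, that get heads. W.h.p.\ $G_T$ and
$G^\circ$ differ in $o(m)$ edges. So it suffices to show that w.h.p.\
$G^\circ$ has a $W$-packing missing $o(m)$ edges.

Put $\theta=3mk(k-1)/(2|G|)=\Theta(\eps)$. We claim that
\begin{align}\label{moments}
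\P(U\subseteq G^\circ)=(1+o(1))\theta^{|U|}
\qquad(U\subseteq G,\ |U|\leq2k).
\end{align}
By (iii), the probability that some draw contains two edges of $U$ is
$O(\log^{3k}n/d_*)=o(\theta^{2k})$. Otherwise the edges of $U$ come from
distinct draws, and summing over the choices of these draws gives the
upper bound, by (i) and (ii). For the lower bound, also require that no
other draw meets $U$. This makes the events in the sum disjoint and
costs a factor $1-O(\theta)$.

For $g\in G^\circ$, let $\deg g$ count the cliques of $(G^\circ,W)$
containing $g$, and put $M=\theta^{k-1}d_*$. Among pairs of cliques of
$H$ containing $g$, only $O(d_*\log^{3k}n)=o(\theta^{2k}d_*^2)$ share a
second edge. So (\ref{moments}) gives
$$\E\sum_{g\in G^\circ}(\deg g-M)^2=o(mM^2).$$
Since $|G^\circ|=O(m)$, w.h.p.\ $\sum_g|\deg g-M|=o(mM)$. Deleting
$o(mM)$ cliques then makes every degree at most $M$ and leaves
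$M|G^\circ|/k-o(mM)$ cliques. Codegrees are at most $\log^{3k}n=o(M)$.
The largest matching from Theorem \ref{nibble} is the required packing.
\end{proof}

Now let $H$ be random, and run the process above whenever $H$ is
typical. Let $B$ be an independent uniform $m$-subset of $[3m]$. Let
$\mathcal E$ be the event that $H$ is typical and has no pool, the
$\partial b_i$ are pairwise disjoint, and $(*)$ holds. By Claim
\ref{nearly} and Proposition \ref{shatter},
\begin{align}\label{lower}
\P(\mathcal E)\geq e^{-o(m)}\,\P(H\text{ is typical and has no pool}).
\end{align}

We compare this with a planted model $\P^*$. Here the $b_i$ are
independent uniform members of $\St$, and $H$ is the union of their
edges and cliques with an independent $\eps^5$-host $(G_0,W_0)$. In the
original model, a given sequence of $3m$ edge-disjoint stars lies in $H$
with probability $w^{3m}$. Given that it does, $H$ has the planted law.
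If also $H$ is typical, then by (i) our process outputs this sequence
with probability at most $e^{o(m)}(|\St|w)^{-3m}$. Summing over
sequences,
\begin{align}\label{planted}
\P(\mathcal E)\leq e^{o(m)}\,\P^*(\mathcal E).
\end{align}

In the planted model, condition on $B$, on $(G_0,W_0)$, and on the $b_i$
with $i\notin B$. Let $W_1$ consist of $W_0$ and the cliques of these
stars. There are $e^{o(m)}$ candidates for the graph $Y$ in $(*)$, and
they are now fixed.

Suppose $\mathcal E$ holds, as witnessed by $Y$. For $i\in B$, every
clique of $b_i$ contains an edge of the center of $b_i$, and such an
edge lies neither in $Y$ nor in any $\nabla b_j$. So no decomposition in
$(*)$ uses a clique of $b_i$. Thus $Y$ absorbs $(b_i)_{i\in B}$ with the
palette $W_1$.

On the other hand, $Y$ is not a pool of $H$, and $W_1\subseteq W$. So
$Y$ is a candidate that, with the palette $W_1$, absorbs $m$ independent
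uniform stars with probability less than $e^{-\gamma m}$. Under our
conditioning the $b_i$ with $i\in B$ are independent and uniform. A
union bound over such candidates gives
$\P^*(\mathcal E)\leq e^{-\gamma m+o(m)}$. With (\ref{lower}) and
(\ref{planted}), this proves the lemma.
\end{proof}

A pool handles most stars. We now use symmetry to show that every star
is handled by most of our pools.

Let $Y$ be a pool. From any family of stars, let $Y$ \emph{accept} a
largest subfamily that it absorbs, chosen uniformly, and \emph{reject}
the rest. Let $\zeta$ be the number of stars rejected. Adding a star
increases $\zeta$ by $0$ or $1$. So for $m$ independent uniform stars,
McDiarmid's inequality gives
$$e^{-\gamma m}\leq\P(\zeta=0)\leq e^{-2(\E\zeta)^2/m},$$
and hence $\E\zeta\leq\sqrt{\gamma/2}\,m$.

Let $\Pi$ be a uniform Poisson process on $\St$ with total intensity
$m/2$. As $\E\max\{|\Pi|-m,0\}=o(1)$, the expected number of stars
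rejected from $\Pi$ is at most $\sqrt\gamma\,m$. For $b\in\St$, let
$f_Y(b)$ be the probability that $b$ is rejected from $\Pi+b$. By
Mecke's formula, $f_Y$ has average at most $2\sqrt\gamma$ on $\St$.

For each $a\in[\ell]$, independently choose a uniformly random pool
$Y_a$ in $H_a$, and put $f_a=f_{Y_a}$. If $H_a$ has no pool, let
$Y_a=\emptyset$, let it reject everything, and put $f_a\equiv1$.

\begin{lem}\label{everystar}
W.h.p.\ $\sum_af_a(b)\leq12\sqrt\gamma\,\ell$ for every $b\in\St$.
\end{lem}
\begin{proof}
The construction is invariant under permutations of $[n]$, and these act
transitively on $\St$. So $\E f_a(b)$ does not depend on $b$, and by
Lemma \ref{pool} it is at most $3\sqrt\gamma$. Since $e^{2x}\leq1+7x$ on
$[0,1]$, we have $\E e^{2f_a(b)}\leq e^{21\sqrt\gamma}$. Lemma
\ref{decouple}, with $\psi_a(H_a)=\E[e^{f_a(b)}\mid H_a]$, now gives
$$\E\exp\Big(\sum_af_a(b)\Big)\leq e^{11\sqrt\gamma\,\ell}.$$
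Thus the bound fails for a given $b$ with probability at most
$e^{-\sqrt\gamma\,\ell}=n^{-\omega(1)}$, while $|\St|=n^{O(1)}$.
\end{proof}

\section{The Absorber}\label{Absorber}

Here we prove Theorem \ref{absorber}. Fix the disjoint hosts of Section
\ref{Outline} and the graphs $Y_a$. We assume that these hosts are
typical, that the conclusion of Proposition \ref{cover} holds for the
$\eps^7$-host, and that the conclusion of Lemma \ref{everystar} holds.

Apply Theorem \ref{omni} to $X$ to get $A$ and $\F$. The graph $A$ need
not lie in $G$. By (\ref{balanced}) we have $\eps^{12}p\geq n^{-1/r}$,
so $\Delta(X\cup A)=O(\eps^{10}pn)$. Proposition \ref{cover} therefore
gives cliques $Q_e\in W'$, for $e\in X\cup A$, with pairwise disjoint
anti-edges
$$N_e=\partial Q_e\setminus\{e\}\subseteq X_0.$$
For $Z\subseteq X\cup A$ write $N(Z)=\bigcup_{e\in Z}N_e$.

We call the members of $\F$ \emph{roots}. The \emph{root cliques} of $F$
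are $F$ itself and the $Q_e$ with $e\in\partial F$. Let $R_F$ be the
union of their vertex sets, and put $J_F=N(\partial F)$.

An edge lies in a root clique for only $O(1)$ roots, and all such edges
lie in $X\cup A\cup X_0$. Hence
\begin{align}\label{rootdeg}
\text{for $i<r$, an $i$-set lies in a root clique for $O(\eps^7pn^{r-i})$ roots.}
\end{align}

\subsection{Gadgets}\label{Gadgets}

For each root $F$ we build a \emph{gadget}, on $R_F$ and boundedly many
new vertices. Call a set of its vertices \emph{light} if it meets $R_F$
in at most $r-1$ vertices, all lying in one root clique.

First, for each $g\in J_F\cup\partial F$ take a block with base $g$ and
$q-r$ new vertices. Call its anti-edge $N'_g$, and define $N'(\cdot)$ as
before. As vectors, $J_F=\sum_{e\in\partial F}\partial Q_e-\partial F$,
so
\begin{align}\label{signed}
N'(J_F)=\sum_{e\in\partial F}N'(\partial Q_e)-N'(\partial F).
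\end{align}

For each root clique $Q$, the graph $N'(\partial Q)$ is an anti-clique.
Attach to it a copy of a fixed graph given by Theorem \ref{gklo}, using
further new vertices. This expresses $N'(\partial Q)$ as a difference of
two sums of cliques. These cliques meet $R_F$ only in $Q$ and have no
edge inside $Q$, so they are light. Substituting into (\ref{signed})
gives multisets $\C^+,\C^-$ of light cliques with
$$\Lambda:=\sum_{K\in\C^+}\partial K=N'(J_F)+\sum_{K\in\C^-}\partial K.$$
Regard $\Lambda$ as a multigraph whose parallel edges are distinct. Then
$\C^+$ partitions $\Lambda$, and $\C^-$ partitions
$\Lambda\setminus N'(J_F)$.

Finally, for each edge of $\Lambda$ take a block with that base and
$q-r$ new vertices. This makes each member of $\C^+$ or $\C^-$ the
center of a star with a light vertex set. Number these stars. There are
at most $h=O(1)$ of them.

The \emph{content} of the gadget is the union of the blocks on $J_F$ and
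the blocks on $\Lambda$. The edges in the content form a graph
$\Gamma_F$, and each of them has a vertex outside $R_F$. By
construction:
\begin{itemize}
\item[(off)] $\Gamma_F$ is the disjoint union of the cliques of the
blocks on $N'(J_F)$ and the anti-cliques with centers in $\C^-$;
\item[(on)] $\Gamma_F\cup J_F$ is the disjoint union of the cliques of
the blocks on $J_F$ and the anti-cliques with centers in $\C^+$.
\end{itemize}
There are $O(1)$ isomorphism types of gadget.

A \emph{placement} for $F$ is an injection of the vertices of its gadget
into $[n]$ that fixes $R_F$ pointwise. We speak of its content, graph,
and stars in the obvious sense. Let $\nu$ be the measure that, for each
root, spreads mass $1$ uniformly over the placements for that root.

\begin{lem}\label{gadgetspread}
\begin{enumerate}[(a)]
\item The placements having a given $b\in\St$ among their stars have
mass $o(m/|\St|)$.
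\item The placements whose content contains a given nonempty set $T$
have mass $O(w_{\eps^7}(T))$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $U\subseteq[n]$ have bounded size $u$. By (\ref{rootdeg}), the
placements that map a light set onto $U$ have mass
\begin{align}\label{light}
\sum_{i<r}O(\eps^7pn^{r-i})\cdot O(n^{i-u})=O(\eps^7pn^{r-u}).
\end{align}
If $U$ is the vertex set of a star, then $|\St|=\Theta(n^u)$, and (a)
follows.

For (b), order the blocks of the content with those on $J_F$ first. The
vertices of a block that are outside its base then avoid $R_F$ and all
earlier blocks. At the cost of a factor $O(1)$, fix the type of the
gadget and the preimages of the vertices spanned by $T$. Let
$T_1,T_2,\dots$ be the nonempty intersections of $T$ with the blocks, in
order.

Suppose $T_1$ spans $u$ vertices. If these include a base in $J_F$, then
there are $O(1)$ possible roots, and placing the vertices correctly has
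mass $O(n^{r-u})$. In this case $T_1$ omits the base. Otherwise the
vertices come from a light set, and (\ref{light}) applies. Either way,
(\ref{weight}) bounds the mass by $O(w_{\eps^7}(T_1))$.

Now let $i\geq2$, and suppose $T_i$ uses $v$ vertices outside the base
of its block. These have not yet been placed, so they contribute a
further factor $O(n^{-v})$. As $T_i$ omits its base, this is
$O(w_{\eps^7}(T_i))$ by (\ref{weight}). Multiplying the bounds gives (b).
\end{proof}

\subsection{Process}\label{Process}

Fix $\gamma$ so that $24h\sqrt\gamma\leq1/10$. We \emph{serve} the
roots, that is, choose placements for them, in rounds. Each round uses
one fresh host and $h$ previously unused graphs $Y_a$.

Consider a round that begins with $j\geq1$ unserved roots and at least
$\ell/2$ unused graphs $Y_a$. Restrict $\nu$ to placements for unserved
roots. Let $Z$ be the union of the graphs of all hosts exposed so far;
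we may assume $\Delta(Z)=O(\eps^2pn)$. Given distinct unused indices
$a_1,\dots,a_h$, call a family of placements \emph{admissible} if
\begin{itemize}
\item their roots are distinct,
\item their graphs are disjoint from $Z$ and from each other, and
\item for each $i$, the family of their $i$th stars is absorbed by
$Y_{a_i}$, with the palette of $H_{a_i}$.
\end{itemize}
Subfamilies of admissible families are admissible. Let $\mu_i(I)$ be the
probability that $I$, together with $i$ independent samples from
$\nu/j$, is admissible. Put $s=\lceil j/8\rceil$.

\begin{clm}\label{dense}
For some choice of $a_1,\dots,a_h$ we have
$\mu_s(\emptyset)\geq200^{-s}$.
\end{clm}
\begin{proof}
\renewcommand{\qedsymbol}{$\square_2$}
Choose the $a_i$ uniformly at random, and take a Poisson process of
placements with intensity $\nu$. For each $i$, their $i$th stars form a
Poisson process on $\St$. By Lemma \ref{gadgetspread}(a), we can add an
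independent Poisson process to it to obtain a copy of $\Pi$. Offer this
copy to $Y_{a_i}$.

Discard a placement if another has the same root, if its graph meets $Z$
or the graph of another placement, or if one of its stars is rejected.
The survivors form an admissible family.

By Mecke's formula, we may count survivors by adding a fixed placement
to the process and finding the probability that it survives. No other
placement has its root with probability $1/e$. Its graph meets another
with probability $o(1)$, by Lemma \ref{gadgetspread}(b). Its $i$th star
$b$ is rejected with probability $\E f_{a_i}(b)\leq24\sqrt\gamma$, by
Lemma \ref{everystar}. Finally, the placements whose graphs meet $Z$
have mass $o(j)$, because $\Delta(Z)=o(n)$ and each edge of $\Gamma_F$
has a vertex outside $R_F$.

So the expected number of survivors is at least
$(1/e-1/10-o(1))j\geq j/4$. Fix indices $a_i$ for which this remains
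true. There are never more than $j$ survivors, so there are at least $s$
with probability at least $1/8$. The expected number of admissible
ordered $s$-tuples of points of the process is $j^s\mu_s(\emptyset)$.
Hence
$$\mu_s(\emptyset)\geq\frac{s!}{8j^s}\geq\frac{(8e)^{-s}}8\geq200^{-s}.\qedhere$$
\end{proof}

Fix such indices, and expose the next fresh host.

\begin{clm}\label{round}
With probability $1-n^{-\omega(1)}$, the fresh host contains the
contents of an admissible family of at least $\eps j/8$ placements.
\end{clm}
\begin{proof}
\renewcommand{\qedsymbol}{$\square_3$}
Call a family $I$ of $u\leq s$ placements \emph{promising} if
$$\mu_{s-u}(I)\geq200^{-s}(2s)^{-u}.$$
Promising families are admissible, and $\emptyset$ is promising. Let $I$
be promising with $u<\eps s$, and let $\G(I)$ be the set of placements
$\phi$ for which $I+\phi$ is promising. Of $s-u$ samples, either all lie
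in $\G(I)$ or some one does not. So
$$\mu_{s-u}(I)\leq\big(\nu(\G(I))/j\big)^{s-u}+s\cdot200^{-s}(2s)^{-u-1}.$$
Since $u\log(2s)=O(s)$, this gives
$$\big(\nu(\G(I))/j\big)^{s-u}\geq\tfrac12\cdot200^{-s}(2s)^{-u}=e^{-O(s)}.$$
As $s-u\geq s/2$, we conclude that $\nu(\G(I))=\Omega(j)$.

Pass to the members of $\G(I)$ of a single gadget type, still of mass
$\Omega(j)$. On these $\nu$ is uniform. By Lemma \ref{gadgetspread}(b),
a nonempty $T$ lies in an $O(\eps^2w_{\eps^5}(T)/j)$ fraction of their
contents. By Lemma \ref{janson}, the fresh host contains one of these
contents with probability $1-e^{-\Omega(j\log^2n)}$.

There are $n^{O(j)}$ choices of $I$, so with probability
$1-n^{-\omega(1)}$ this holds for all of them. We can then grow a
promising family inside the host, one placement at a time, until it has
at least $\eps s$ members.
\end{proof}

Use the family from Claim \ref{round} to serve its roots. Each round
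serves at least an $\eps/8$ fraction of the unserved roots, and
$|\F|\leq n^q$. So w.h.p.\ all roots are served within
$O(\eps^{-2})=o(\ell)$ rounds, and we run out of neither hosts nor
graphs $Y_a$.

\subsection{Absorbing}

From now on $\Gamma_F$ denotes the graph of the placement chosen for
$F$. Let
$$A^*=N(X\cup A)\cup\bigcup_{F\in\F}\Gamma_F\cup\bigcup_{a\in[\ell]}Y_a.$$
This is a disjoint union, and it is contained in $G'\setminus X$.

Suppose that $L\subseteq X$ and $A^*\cup L$ is divisible. The graphs
$A$, $\Gamma_F$, and $Y_a$ are divisible, and $N_e\equiv-e$ modulo
divisible vectors. So $A^*\cup L\equiv L-X$, and $X\setminus L$ is
divisible. By Theorem \ref{omni}, some $\F'\subseteq\F$ decomposes
$A\cup(X\setminus L)$.

We now decompose $A^*\cup L$. First use the cliques $Q_e$ with $e\in L$.
They cover $L\cup N(L)$, and the rest of $N(X\cup A)$ is the disjoint
union of the graphs $J_F$ with $F\in\F'$. Next apply (on) for $F\in\F'$
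and (off) for $F\in\F\setminus\F'$. The cliques that arise belong to
$W'$.

What remains consists of the $Y_a$ and some anti-cliques. Give the $i$th
anti-clique of a placement, if it remains, to the graph $Y_{a_i}$ from
the round in which that placement was chosen. By admissibility, each
$Y_a$ together with the anti-cliques it receives is $W'$-decomposable.
This proves Theorem \ref{absorber}. \qed

\section{The Bulk}\label{Bulk}

It remains to prove Lemma \ref{bulk}. Fix $H'$ and $A^*$. Let $K'$ be
the complement of $G'$, and let $Z=G'\setminus(X\cup A^*)$. We must
cover
$$V=Z\cup(G''\cap K').$$
We first solve a fractional version of this problem in $Z\cup K'$.

For each $e\in Z$, spread weight $1$ equally over the $(1-o(1))D$
cliques that contain $e$ and have all other edges in $K'$. An edge
$g\in K'$ meets $O(\eps^2pn^{r-i})$ edges of $Z$ in exactly $i<r$
vertices, and shares $O(n^{q-2r+i})$ cliques with each. So $g$ receives
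total weight $O(\eps^2p)$. Also give weight $p''/D$ to each clique of
$K'$. Every $g\in K'$ now has total weight $p''+O(\eps^2p)$.

We remove these errors as in \cite{GKLO}. The inclusion matrix of
$r$-sets against $q$-sets in a $(q+r)$-set $U$ is invertible \cite{Got}.
So for each edge $g\subseteq U$ there is a bounded real weighting of the
cliques in $U$ with total $1$ at $g$ and $0$ at every other edge.
Average it over the $\Theta(n^q)$ sets $U\supseteq g$ that are complete
in $K'$, multiply by the error at $g$, and subtract. Do this for every
$g\in K'$. A clique lies in $O(n^r)$ sets $U$, so its weight changes by
$O(\eps^2p/D)$ in all. We obtain nonnegative weights $z(Q)$ with total
$1$ at each edge of $Z$ and total $p''$ at each edge of $K'$.

Now expose $H''$. Call a weighted clique $Q$ \emph{live} if $Q\in W''$
and $\partial Q\subseteq V$, and put
$$x(Q)=z(Q)/\P(Q\text{ is live}).$$
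For both kinds of clique, $x(Q)=O(1/d)$. For $e\in Z\cup K'$, given that
$e\in V$, the live cliques containing $e$ have expected total $x$-weight
exactly $1$. For $e \in Z$ this total is a weighted count of extensions,
so Lemma \ref{counts} applies. The same is true of the contribution of
the cliques of $K'$ to an edge $g\in K'$.

The cliques through $g\in K'$ that have an edge in $Z$ need a separate
check. Let $U\supseteq g$ have $u$ vertices, with $r<u<q$. We bound the
expected number of these cliques that contain $U$, lie in $W''$, and
have all their $K'$-edges not inside $U$ in $G''$. There are
$O(n^{q-u})$ cliques with their $Z$-edge inside $U$. There are
$O(pn^{q-u})$ others, each needing one edge fewer from $G''$. So the
expectation is $O(n^{q-u}\pi p^{k-\binom ur})=o(1)$, and the proof of
Lemma \ref{counts} applies to this contribution too.

Thus w.h.p.\ the live cliques have total $x$-weight $1\pm d^{-1/3}$ at
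every edge of $V$. Also $H$ is w.h.p.\ typical, so each edge lies in at
most $2d$ cliques of $H$.

Form a $k$-uniform multihypergraph on $V\sqcup X_1$ as follows. Take
$\lfloor d^2x(Q)\rfloor$ copies of $\partial Q$ for each live $Q$. As
reserve edges, take $\lfloor d/2\rfloor$ copies of $\partial Q$ for each
clique $Q$ of $H$ with one edge in $V$ and the others in $X_1$. Put
$M=(1+2d^{-1/3})d^2$. Then:
\begin{itemize}
\item degrees inside $V$ are $(1\pm2d^{-1/3})d^2$, and so lie between
$(1-M^{-1/7})M$ and $M$;
\item codegrees are $O(d\log^{3k}n)$, which is at most $M^{6/7}$;
\item members of $X_1$ have degree at most $d^2\leq M$;
\item members of $V$ lie in $\Omega(\eps^{10k}M)$ reserve edges, since
the host with graph $X_1$ is typical.
\end{itemize}
Let $\alpha$ be given by Theorem \ref{reserves} for $\beta=1/7$, and fix
$C=\max\{40k,10k/\alpha\}$. Then $M^{-\alpha}\leq\eps^{20k}$, so Theorem
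\ref{reserves} gives a matching that covers $V$. This proves Lemma
\ref{bulk}, and with it Theorem \ref{main}. \qed

\end{document}
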